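\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=16cm,hmarginratio=1:1]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\sC}{\mathscr C}
\newcommand{\tC}{\widetilde{\mathscr C}}
\newcommand{\oB}{\mathring{\mathcal B}}
\newcommand{\bs}{\mathbf s}
\newcommand{\ts}{\widetilde{\mathbf s}}
\newcommand{\bt}{\mathbf t}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfb}{\mathbf b}
\newcommand{\bfc}{\mathbf c}
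\newcommand{\bfg}{\mathbf g}
\newcommand{\bfh}{\mathbf h}
\newcommand{\bfj}{\mathbf j}
\newcommand{\bfn}{\mathbf n}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Categorification of Kac--Moody Richardson varieties]
{Monoidal Categorification of Kac--Moody Open Richardson Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $v\le w$ be Weyl group elements of any symmetrizable Kac--Moody type. We
prove that the Grothendieck ring of $\sC_{w,v}$ is the upper quantum cluster
algebra of the Bao--Ye--M\'enard seed with non-invertible frozen variables,
and that its localization is the quantum cluster algebra of this seed. In
symmetric type this yields a monoidal categorification, previously known for
all $v\le w$ only in finite $ADE$ type. We also prove that the coordinate ring
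of every Kac--Moody open Richardson variety is a cluster algebra. The
localization is necessary: examples in types $D_4$ and $A_7$ disprove a
conjecture of Kashiwara, Kim, Oh and Park.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a symmetrizable Kac--Moody group $G$ over $\CC$, opposite Borel subgroups
$B^\pm$, and elements $v\le w$ of the Weyl group $W$. The \emph{open
Richardson variety}
\[
\oB_{v,w}=(B^+wB^+/B^+)\cap(B^-vB^+/B^+)
\]
is a closed subvariety of the Schubert cell $\oB_w=B^+wB^+/B^+$.

Leclerc \cite{Lec16} conjectured a cluster structure on $\CC[\oB_{v,w}]$ in
finite $ADE$ type, and M\'enard \cite{Men22} produced an explicit seed by
mutating a seed of $\CC[\oB_w]$ and deleting vertices. In finite type,
$\CC[\oB_{v,w}]$ is a cluster algebra by \cite{CGGLSS25,GLSB26}. Those proofs
go through braid varieties and use the longest element of $W$. Bao--Ye
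\cite{BY25} extended M\'enard's seed to all symmetrizable types and identified
$\CC[\oB_{v,w}]$ with its \emph{upper} cluster algebra. The equality with the
cluster algebra remained open; see for instance the introduction of
\cite{Che26}.

Kashiwara--Kim--Oh--Park \cite{KKOP18,KKOP23} attached to $v\le w$ a monoidal
category $\sC_{w,v}$ of quiver Hecke modules and its localization $\tC_{w,v}$.
For $v=e$ in symmetric type, $\sC_{w,v}$ is the monoidal categorification
$\sC_w$ of Kang--Kashiwara--Kim--Oh \cite{KKKO18}. Let
$\bs=\bs(\overline v,\overline w)$ be the Bao--Ye--M\'enard seed of a reduced
expression $\overline w$. We write $\cA_q(\bs)$ and $U_q(\bs)$ for its quantum
cluster algebra and upper quantum cluster algebra over $\ZZ[q^{\pm1/2}]$, and
we add a bar when the frozen variables are not inverted. In symmetric type,
Bi \cite[Theorem~1.2]{Bi26} proved
$\overline\cA_q(\bs)\subset K(\sC_{w,v})$, and he proved
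$K(\tC_{w,v})=\cA_q(\bs)$ in finite $ADE$ type. Kashiwara--Kim--Oh--Park
\cite{KKOP26} obtained
\begin{equation}\label{eq:sandwich}
\overline\cA_q(\bs)\subset K(\sC_{w,v})\subset\overline U_q(\bs)
\end{equation}
in symmetric type, and conjectured that
$\overline\cA_q(\bs)=\overline U_q(\bs)$.

We show that the second inclusion in \eqref{eq:sandwich} is always an equality.
The first becomes an equality after localization, but can be strict before.

\begin{theorem}[Theorems~\ref{thm:quantum} and~\ref{thm:classical}]\label{thm:A}
In every symmetrizable Kac--Moody type, and for all $v\le w$,
\[
K(\sC_{w,v})=\overline U_q(\bs),\qquad
K(\tC_{w,v})=\cA_q(\bs)=U_q(\bs),\qquad
\CC[\oB_{v,w}]=\cA(\bs)=U(\bs).
\]
In symmetric type, $\tC_{w,v}$ is a monoidal categorification of $\cA_q(\bs)$.
\end{theorem}

\begin{theorem}[Theorem~\ref{thm:counter}]\label{thm:B}
Suppose that the Dynkin diagram has a full subdiagram of type $D_4$ or $A_7$.
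Then there are $v\le w$ such that, for every reduced expression of $w$,
\[
\overline\cA_q(\bs)\subsetneq K(\sC_{w,v})=\overline U_q(\bs).
\]
\end{theorem}

Thus the conjecture of \cite{KKOP26} fails in types $A_n$ $(n\ge7)$, $D_n$
$(n\ge4)$, $E_6$, $E_7$ and $E_8$. We do not determine the smallest $n$ for
which it fails in type $A_n$. In non-symmetric type we do not claim that
cluster monomials are classes of simple modules. That the equality of a cluster
algebra with its upper cluster algebra can depend on inverting frozen variables
was observed in other examples in \cite{BMS19}.

The proof of Theorem~\ref{thm:A} rests on one map. Expand an element of
$K(\sC_w)$ in the mutated seed from which $\bs$ is cut out, and discard every
Laurent monomial that involves a deleted variable. We prove that this map is a
ring homomorphism, that it fixes $K(\sC_{w,v})$, and that on each cluster
monomial it is either zero or one of Qin's freezing operators. By Qin's theorem
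\cite{Qin24}, its image therefore lies in $\cA_q(\bs)$. At $q=1$ the map is
restriction from $\oB_w$ to $\oB_{v,w}$.

Several other ingredients come from earlier work. The use of the Bruhat atlas
to study $\bs$ is due to Bao--Ye. The relation between $\bs$ and minors goes
back to \cite{Lec16,Bi26}. We prove the version we need by an induction which
is a commutative analogue of the construction with the operators
$\mathcal K_i$ and $\mathcal F_i$ in \cite{KKOP26}. Our degree functions were
suggested by the right braiders of \cite{KKOP24}.

\medskip
\noindent\textbf{Structure of the paper.}
Section~\ref{sec:cluster} gives a criterion for $\cA=U$ after deleting
vertices. Section~\ref{sec:richardson} describes the mutated seed on the
Schubert cell. Section~\ref{sec:minors} treats quantum minors and the
categories $\sC_{w,v}$. Both theorems are proved in Section~\ref{sec:main}.

\section{Cluster algebras}\label{sec:cluster}

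\subsection{Definitions and known results}
Put $\KK=\ZZ[q^{\pm1/2}]$. A quantum seed $\bt$ \cite{BZ05} has a vertex set
$J=J_{\rm uf}\sqcup J_{\rm fr}$, an exchange matrix $B=(b_{pk})$ with columns
$\bfb_k\in\ZZ^J$ for $k\in J_{\rm uf}$, and a skew-symmetric form $\Lambda$ on
$\ZZ^J$ such that
\begin{equation}\label{eq:compatible}
\Lambda(\bfa,\bfb_k)=2d_ka_k\qquad(\bfa\in\ZZ^J,\ k\in J_{\rm uf}).
\end{equation}
The $d_k$ are positive integers, unchanged by mutation. In particular, $B$ has
full rank. The quantum torus $\cT(\bt)$ has a $\KK$-basis $X^\bfa$ with
$X^\bfa X^{\bfa'}=q^{\Lambda(\bfa,\bfa')/2}X^{\bfa+\bfa'}$. The
\emph{exponents} of an element are the $\bfa$ that occur in it. For
$J'\subset J$, let $\cT_{J'}$ be the span of the $X^\bfa$ with
$\bfa\in\ZZ^{J'}$. Mutation at $k$ replaces $X_k=X^{\mathbf e_k}$ by
\[
X_k'=X^{-\mathbf e_k+[\bfb_k]_+}+X^{-\mathbf e_k+[-\bfb_k]_+}.
\]

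The algebra $\overline\cA_q(\bt)$ is generated by the cluster variables of all
seeds, frozen ones included. The algebra $\overline U_q(\bt)$ consists of the
elements which, in every seed, are Laurent polynomials without negative powers
of frozen variables. Inverting the frozen variables gives
$\cA_q(\bt)\subset U_q(\bt)$. A \emph{cluster monomial} is a monomial with
nonnegative exponents in some seed. In a \emph{localized} cluster monomial the
frozen exponents are arbitrary. For the classical objects, with $q^{1/2}=1$ and
coefficients in $\CC$, we drop the subscript $q$ and write $x^\bfa$.

\begin{lemma}[{\cite[Section~5]{BZ05}, \cite{BFZ05}}]\label{lem:member}
Let $Y\in\cT(\bt)$, and let $Y_{k,n}$ be the sum of its terms in which $X_k$
has exponent $-n$. Then $Y\in\overline U_q(\bt)$ if and only if, for all $n>0$,
\[
Y_{k,n}=0\quad(k\in J_{\rm fr}),\qquad
Y_{k,n}\in\cT_{J\setminus\{k\}}\,(X_k')^n\quad(k\in J_{\rm uf}).
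\]
The same holds at $q=1$.
\end{lemma}

Here the conditions at mutable vertices define the upper bound, which equals
$U_q(\bt)$ by the cited results. The conditions at frozen vertices can be
tested in one seed, since no frozen variable divides an exchange binomial.
As $X_k'$ has two distinct terms, the lemma shows that \emph{a Laurent monomial
in $\overline U_q(\bt)$ or $\overline U(\bt)$ has nonnegative exponents}.

Every cluster monomial $Z$ has an expansion
\begin{equation}\label{eq:pointed}
Z=\sum_{\bfn\in\ZZ_{\ge0}^{J_{\rm uf}}}f_\bfn X^{\bfg-B\bfn},
\qquad f_\bfn\in\KK,\quad f_{\mathbf 0}=1,
\end{equation}
which specializes to that of the corresponding classical cluster monomial; see
\cite{FZ07,GHKK18} and \cite[Section~2.2]{Qin24}.

\begin{theorem}[{Qin \cite[Theorem~1.1]{Qin24}}]\label{thm:qin}
Let $J'\subset J_{\rm uf}$. The sum of the terms of \eqref{eq:pointed} with
$\bfn$ supported in $J'$ is a localized cluster monomial for the seed obtained
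from $\bt$ by freezing $J_{\rm uf}\setminus J'$. The same holds at $q=1$.
\end{theorem}

These results are usually written with $\bfg+B\bfn$. Our form follows on
replacing $(q,\Lambda,B)$ by $(q^{-1},-\Lambda,-B)$, which changes neither the
torus nor the cluster monomials.

\subsection{Deleting vertices}\label{sec:delete}
Let $\ts$ be a quantum seed with vertex set $J\sqcup E$. Let $J_{\rm uf}$ be
the set of its mutable vertices $k\in J$ with $\bfb_k\in\ZZ^J$. Restricting to
$J$, with mutable set $J_{\rm uf}$, gives a quantum seed $\bs$ with
$\cT(\bs)=\cT_J$. We say that $\bs$ is obtained by \emph{deleting $E$ and
freezing its neighbors}. The conditions $\bfb_k\in\ZZ^J$ $(k\in J_{\rm uf})$
persist under mutations in $J_{\rm uf}$. Hence cluster monomials of $\bs$ are
cluster monomials of $\ts$.

The next two results, and their proofs, are also valid at $q=1$.

\begin{lemma}\label{lem:intersection}
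We have $\overline U_q(\ts)\cap\cT_J=\overline U_q(\bs)$.
\end{lemma}

\begin{proof}
For $Y\in\cT_J$ we compare the conditions of Lemma~\ref{lem:member} for the two
seeds. At $k\in E$ the condition for $\ts$ is empty. At a vertex of $J$ that is
frozen in $\ts$, the two conditions coincide.

For the other vertices, grade the domain $\cT(\ts)$ by $\ZZ^E$, so that $\cT_J$
is the part of degree zero. If $k\in J_{\rm uf}$, then $X'_k$ has degree zero.
So $Y_{k,n}=Y'(X'_k)^n$ forces $Y'\in\cT_J$, and the conditions agree. If
$k\in J\setminus J_{\rm uf}$ is mutable in $\ts$, then $X_k'$ is not
homogeneous. No nonzero multiple of it is then homogeneous, so the condition
for $\ts$ says $Y_{k,n}=0$. This is the condition for $\bs$.
\end{proof}

Let $\pi\colon\cT(\ts)\to\cT_J$ be the linear map that fixes $X^\bfa$ for
$\bfa\in\ZZ^J$ and kills all other monomials.

\begin{proposition}\label{pro:retraction}
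Suppose that $\overline\cA_q(\ts)=\overline U_q(\ts)$, and that there are
linear forms $\delta_0,\dots,\delta_m\colon\ZZ^{J\sqcup E}\to\mathbb Q$ with
the following properties.
\begin{enumerate}
\item[(D1)] $\bigcap_l\ker\delta_l=\ZZ^J$.
\item[(D2)] For each mutable vertex $k$ of $\ts$ and each $l$, one has
$\delta_l(\bfb_k)\le0$. If moreover $k\in E$, then $\bfb_k\notin\ZZ^J$.
\item[(D3)] Each $\delta_l$ is nonnegative on the exponents of every classical
cluster monomial of $\ts$.
\end{enumerate}
Then $\pi$ is an algebra homomorphism on $\overline\cA_q(\ts)$. It sends each
cluster monomial to zero or to a localized cluster monomial of $\bs$, and
\[
\overline U_q(\bs)\subset\pi\bigl(\overline\cA_q(\ts)\bigr)\subset\cA_q(\bs).
\]
In particular, $\cA_q(\bs)=U_q(\bs)$.
\end{proposition}

\begin{proof}
Write a cluster monomial $Z$ of $\ts$ as in \eqref{eq:pointed}. Since $B$ is
injective and $f_{\mathbf 0}=1$, the exponent $\bfg$ survives at $q=1$. So
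$\delta_l(\bfg)\ge0$ by (D3). By (D2),
\begin{equation}\label{eq:nonneg}
\delta_l(\bfg-B\bfn)=\delta_l(\bfg)+\sum_kn_k\bigl(-\delta_l(\bfb_k)\bigr)
\end{equation}
is a sum of nonnegative terms. Thus $\overline\cA_q(\ts)$ lies in the
subalgebra spanned by the $X^\bfa$ with all $\delta_l(\bfa)\ge0$. By (D1), the
restriction of $\pi$ to this subalgebra is the quotient by the ideal spanned by
the $X^\bfa$ with some $\delta_l(\bfa)>0$. Hence it is multiplicative.

By \eqref{eq:nonneg} and (D1), we have $\bfg-B\bfn\in\ZZ^J$ exactly when
$\bfg\in\ZZ^J$ and $\bfb_k\in\ZZ^J$ for all $k$ with $n_k>0$. By (D2), the last
condition says that $\bfn$ is supported in $J_{\rm uf}$. So $\pi(Z)=0$ if
$\bfg\notin\ZZ^J$. Otherwise, Theorem~\ref{thm:qin} shows that $\pi(Z)$ is a
localized cluster monomial for the seed on $J\sqcup E$ with mutable set
$J_{\rm uf}$. Such an element is the normalized product of a localized cluster
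monomial of $\bs$ and some $X^\bfa$ with $\bfa\in\ZZ^E$. Here $\bfa=0$, because
$\pi(Z)\in\cT_J$.

This proves the second inclusion. For the first, Lemma~\ref{lem:intersection}
gives $\overline U_q(\bs)=\overline\cA_q(\ts)\cap\cT_J$, and $\pi$ is the
identity on this set.
\end{proof}

\subsection{The seed of a leftmost subexpression}\label{sec:seed}
Let $(c_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix, with
$c_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. Let $\varpi_i$ be the
fundamental weights, $\rho=\sum_i\varpi_i$, and
$Q^+=\sum_i\ZZ_{\ge0}\alpha_i$. Let $\Phi^\pm$ be the sets of positive and
negative roots. We normalize the invariant form by
$(\alpha_i,\alpha_i)\in2\ZZ_{>0}$. We call $u'$ a \emph{prefix} of $u\in W$ if
$\ell(u)=\ell(u')+\ell(u'^{-1}u)$.

Fix a reduced expression $\overline w=(i_1,\dots,i_r)$ of $w$, and put
$w_k=s_{i_1}\cdots s_{i_k}$. The \emph{color} of the position $k$ is $i_k$. Let
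$k^+$ be the next position of that color, or $\infty$ if there is none. We
denote the positions of color $j$ by $(j,1)<\dots<(j,n_j)$.

The seed $\bs(\overline w)$ has vertices $1,\dots,r$, and $k$ is frozen if
$k^+=\infty$. Its quiver has the arrows $k^+\to k$, and the arrows $p\to k$ for
$p<k<p^+<k^+$. An arrow $p\to k$ means $(b_{pk},b_{kp})=(1,-1)$ if the colors
agree, and $(b_{pk},b_{kp})=(-c_{i_pi_k},c_{i_ki_p})$ otherwise. Arrows between
frozen vertices are ignored. The form is
\[
\Lambda(\mathbf e_k,\mathbf e_p)
=(w_k\varpi_{i_k}+\varpi_{i_k},\,w_p\varpi_{i_p}-\varpi_{i_p})\qquad(k>p),
\]
and \eqref{eq:compatible} holds with $d_k=(\alpha_{i_k},\alpha_{i_k})/2$.

For $v\le w$, put $\overline v_0=e$. If $s_{i_k}$ is a left descent of
$\overline v_{k-1}^{-1}v$, select the position $k$ and put
$\overline v_k=\overline v_{k-1}s_{i_k}$. Otherwise put
$\overline v_k=\overline v_{k-1}$. The selected positions
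$P=\{p_1<\dots<p_m\}$ form the \emph{leftmost subexpression} $\overline v$ of
$v$. Write $j_l=i_{p_l}$ and $v^l=s_{j_1}\cdots s_{j_l}$, so that $v^m=v$.

\begin{definition}[\cite{Men22,BY25}, in the form of {\cite[Section~2.2]{Bi26}}]
\label{def:seed}
Let $a_l$ and $a'_l$ be the numbers of selected and unselected positions
$k\le p_l$ of color $j_l$. Put
\[
\widetilde\mu_l=\mu_{(j_l,\,n_{j_l}-a_l)}\circ\dots\circ\mu_{(j_l,\,a'_l+1)},
\qquad
\ts=\widetilde\mu_m\circ\dots\circ\widetilde\mu_1\bigl(\bs(\overline w)\bigr),
\]
where $\widetilde\mu_l$ is the identity if $a_l+a_l'=n_{j_l}$. Let
$E=\{(j_l,n_{j_l}-a_l+1)\mid1\le l\le m\}$, and let $J$ be its complement. The
seed $\bs=\bs(\overline v,\overline w)$ is obtained from $\ts$ by deleting $E$
and freezing its neighbors.
\end{definition}

\section{Kac--Moody open Richardson varieties}\label{sec:richardson}

\subsection{Minors and the Bruhat atlas}
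Let $G$ be the simply connected minimal Kac--Moody group. Let $U^\pm$ be its
unipotent subgroups and $\sx_i,\sy_i$ its simple root homomorphisms. The
elements $\dot s_i=\sx_i(-1)\sy_i(1)\sx_i(-1)$ determine representatives
$\dot u$ of all $u\in W$. Put
\[
N(u)=U^+\cap\dot uU^-\dot u^{-1},\qquad R_w=\CC[\oB_w].
\]
The group $N(u)$ is finite-dimensional, with roots $\Phi^+\cap u\Phi^-$, and it
acts on $\oB_w$ by left translation. A function $f$ has \emph{weight} $\beta$
if $f(tF)=\beta(t)f(F)$ for all flags $F$ and all $t$ in the maximal torus. We
use the same term on $N(u)\cong\oB_u$.

For dominant $\lambda$, let $\Delta_\lambda$ be the matrix coefficient of the
highest weight vector of the integrable module $V(\lambda)$. It is left
$U^-$-invariant and right $U^+$-invariant. Define the minors in $R_w$ by
\[
\Delta(w_k\lambda,u\lambda)\colon\ n\dot wB^+\longmapsto
\Delta_\lambda(\dot u^{-1}n\dot w_k)\qquad(n\in U^+).
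\]
This minor has weight $u\lambda-w_k\lambda$, is multiplicative in $\lambda$,
and is nonzero for $u\le w_k$. The variables of the classical seed
$\bs(\overline w)$ are $\Delta(w_k\varpi_{i_k},\varpi_{i_k})$; see
Theorem~\ref{thm:ambient}.

\begin{lemma}\label{lem:atlas}
Let $u\le w$, and let $\Omega_u\subset\oB_w$ be the open set where
$\Delta(w\rho,u\rho)\ne0$. There is an isomorphism
$\Omega_u\cong N(u)\times\oB_{u,w}$ with the following properties.
\begin{enumerate}
\item The fibers of the second projection are the $N(u)$-orbits, and each
$F\in\oB_{u,w}$ corresponds to $(1,F)$.
\item If $u'$ is a prefix of $u$ and $\lambda$ is dominant, then
$\Delta(w\lambda,u'\lambda)/\Delta(w\lambda,u\lambda)$ is the pullback of a
nonzero function of weight $u'\lambda-u\lambda$ on $N(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Omega_u=\oB_w\cap\dot uU^-B^+/B^+$. Each
$g\in\dot uU^-\dot u^{-1}$ factors uniquely as $g=g_1g_2=h_1h_2$, with
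$g_1,h_2\in N(u)$ and $g_2,h_1\in U^-\cap\dot uU^-\dot u^{-1}$. The map
$g\dot uB^+\mapsto(h_2,g_2\dot uB^+)$ is an isomorphism from
$\dot uU^-B^+/B^+$ to $N(u)\times B^-uB^+/B^+$; see
\cite[Lemma~2.2]{KWY13} and \cite[Section~3.1]{BY25}. Since $g_1\in U^+$, it
restricts to an isomorphism as stated, and (1) is clear.

In (2) we have $\dot u'^{-1}h_1\dot u'\in U^-$. So the value of the quotient at
$g\dot uB^+$ is
\[
\Delta_\lambda(\dot u'^{-1}g\dot u)/\Delta_\lambda(\dot u^{-1}g\dot u)
=\Delta_\lambda(\dot u'^{-1}h_2\dot u).
\]
This is the minor $\Delta(u\lambda,u'\lambda)$ on $N(u)\cong\oB_u$.
\end{proof}

\subsection{The variables of the mutated seed}
Let $\Gamma$ be the group of Laurent monomials in the variables of the
classical seed $\ts$. Let $\Gamma_J$ be the subgroup generated by those indexed
by $J$. Put
\[
\xi_k=\Delta(w_k\varpi_{i_k},\overline v_k\varpi_{i_k})\quad(k\notin P),\qquad
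\eta_l=\Delta(w\varpi_{j_l},v^{l-1}\varpi_{j_l})\quad(1\le l\le m).
\]
In symmetric type, more precise forms of the next result appear in
\cite{Bi26,KKOP26}.

\begin{proposition}\label{pro:monomial}
The $\xi_k$ form a basis of $\Gamma_J$. The minors $\Delta(w\lambda,v^l\lambda)$,
for $0\le l\le m$ and $\lambda$ dominant, lie in $\Gamma$. The classes of
$\eta_1,\dots,\eta_m$ form a basis of $\Gamma/\Gamma_J$.
\end{proposition}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Put $i=i_1$. A
superscript $\flat$ refers to the word $\overline w^\flat=(i_2,\dots,i_r)$,
whose positions we number $2,\dots,r$. Thus $w^\flat_k=s_iw_k$.

\medskip\noindent\textit{Step 1: two embeddings.}
The map $(z,F)\mapsto\sx_i(z)\dot s_iF$ identifies $\CC\times\oB_{w^\flat}$
with $\oB_w$, and $z$ is the first variable of $\bs(\overline w)$. Define
embeddings $\kappa,\tau\colon\CC(\oB_{w^\flat})\to\CC(\oB_w)$ by
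\[
(\kappa f)(z,F)=f\bigl(\sx_i(-z^{-1})F\bigr),\qquad(\tau f)(z,F)=f(F).
\]
In $SL_2$ we have
\[
\sx_i(z)\dot s_i=\sy_i(z^{-1})\,\alpha_i^\vee(z)\,\sx_i(-z^{-1})
=\dot s_i\,\sy_i(-z).
\]
If $s_iu>u$, then $\dot u^{-1}\sy_i(\CC)\dot u\subset U^-$. For such $u$ and all
$k\ge1$, it follows that
\begin{align}
\Delta(w_k\lambda,u\lambda)
&=z^{\langle\alpha_i^\vee,u\lambda\rangle}\,
\kappa\,\Delta(w^\flat_k\lambda,u\lambda),\label{eq:kappa}\\
\Delta(w_k\lambda,s_iu\lambda)&=\tau\,\Delta(w^\flat_k\lambda,u\lambda).
\label{eq:tau}
\end{align}

We also record the arrows of $\bs(\overline w)$ between the color $i$ and a
vertex $p$ of another color. Let $\sigma(p)\ge1$ be the number of positions of
color $i$ before $p$, and put $\sigma(\infty)=n_i$. There are no such arrows if
$\sigma(p)=\sigma(p^+)$. Otherwise they are
\begin{equation}\label{eq:arrows}
(i,\sigma(p))\longrightarrow p\longrightarrow(i,\sigma(p^+)).
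\end{equation}

\medskip\noindent\textit{Step 2: the case $s_iv>v$.}
Here $1\notin P$ and $v\le w^\flat$. In position labels,
Definition~\ref{def:seed} gives the same mutations and the same set $E$ for
$(v,\overline w)$ as for $(v,\overline w^\flat)$. Also $J=\{1\}\sqcup J^\flat$.

Removing the vertex $1$ from the quiver of $\overline w$ leaves the quiver of
$\overline w^\flat$. By \eqref{eq:kappa}, the initial variables satisfy
$x_k=z\,\kappa(x_k^\flat)$ if $k\ge2$ has color $i$, and
$x_k=\kappa(x_k^\flat)$ for the other colors. For mutable $k\ge2$, we have
$\sum_{i_p=i}b_{pk}=0$. This is clear if $i_k=i$, and otherwise it follows from
\eqref{eq:arrows}. Therefore $\widehat y_k:=x^{\bfb_k}$ equals
$\kappa(\widehat y^\flat_k)$.

The last equalities persist under mutations at vertices $\ge2$, because the
mutation rule for the $\widehat y_k$ involves only the principal part of the
exchange matrix \cite[Proposition~3.9]{FZ07}. Since
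$x_k'=x^{-\mathbf e_k+[-\bfb_k]_+}(1+\widehat y_k)$, corresponding cluster
variables continue to agree up to powers of $z$. Hence
\[
\Gamma=z^\ZZ\times\kappa(\Gamma^\flat),\qquad
\Gamma_J=z^\ZZ\times\kappa(\Gamma^\flat_{J^\flat}).
\]
Every prefix $u$ of $v$ satisfies $s_iu>u$, and $\xi_1=z$. So
\eqref{eq:kappa} and the induction hypothesis give all three assertions.

\medskip\noindent\textit{Step 3: the case $s_iv<v$.}
Here $p_1=1$, and $\widetilde\mu_1$ mutates at $(i,1),\dots,(i,n_i-1)$ in this
order. We recall its well-known effect. Arrows at $(i,0)$ are to be omitted.

By induction on $s$, the arrows at $(i,s)$ just before its mutation are as
follows. There is one arrow from each of $(i,s\pm1)$. There is an arrow to each
$p$ of another color with $\sigma(p)\le s<\sigma(p^+)$, that is, to the last
position of each other color before $(i,s+1)$. Indeed, the mutation reverses
these arrows and adds arrows $(i,s\pm1)\to p$. The one from $(i,s-1)$ cancels
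an arrow reversed at the previous step, unless $s=\sigma(p)$. The one from
$(i,s+1)$ cancels the second arrow of \eqref{eq:arrows} if $s+1=\sigma(p^+)$.
This gives the description at $(i,s+1)$.

At the end, \eqref{eq:arrows} has become
$(i,\sigma(p)-1)\to p\to(i,\sigma(p^+)-1)$. There are arrows $(i,s+1)\to(i,s)$
for $s\le n_i-2$, and the arrows among the other colors are unchanged. In
colored labels this is the quiver of $\overline w^\flat$, with one extra vertex
$(i,n_i)$. The extra vertex is adjacent to no mutable vertex of
$\bs(\overline w^\flat)$.

For $k=(i,s)$, the determinantal identity (\cite[Theorem~1.17]{FZ99}; see
\cite{Wil13} for Kac--Moody groups) reads
\begin{multline*}
\Delta(w_k\varpi_i,\varpi_i)\,\Delta(w_{k^+}\varpi_i,s_i\varpi_i)\\
=\Delta(w_k\varpi_i,s_i\varpi_i)\,\Delta(w_{k^+}\varpi_i,\varpi_i)
+\prod_{j\ne i}\Delta(w_{k^+}\varpi_j,\varpi_j)^{-c_{ji}}.
\end{multline*}
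As $\Delta(w_1\varpi_i,s_i\varpi_i)=1$, induction on $s$ shows that this is the
exchange relation at $(i,s)$. The new variable there is
$\Delta(w_{k^+}\varpi_i,s_i\varpi_i)$. Since $s_i\varpi_j=\varpi_j$ for
$j\ne i$, formula \eqref{eq:tau} shows that after $\widetilde\mu_1$ the
variable at each $(j,s)\ne(i,n_i)$ is $\tau(x^\flat_{(j,s)})$. The variable at
$(i,n_i)$ is $\eta_1$.

In colored labels, $\widetilde\mu_2,\dots,\widetilde\mu_m$ are the mutation
sequences of $(s_iv,\overline w^\flat)$, and $J=J^\flat$. Hence
\[
\Gamma=\eta_1^\ZZ\times\tau(\Gamma^\flat),\qquad
\Gamma_J=\tau(\Gamma^\flat_{J^\flat}).
\]
The minor $\Delta(w\lambda,\lambda)$ is a monomial in the frozen variables of
$\bs(\overline w)$. All the remaining assertions follow from \eqref{eq:tau} and
the induction hypothesis.
\end{proof}

\section{Quantum minors and quiver Hecke algebras}\label{sec:minors}

\subsection{The categories and their Grothendieck rings}
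We follow the conventions of \cite{KKOP18}, but take weights in $Q^+$ and
extend scalars to $\KK$. The Grothendieck ring of finite-dimensional graded
modules over a quiver Hecke algebra is the integral form $A_q(\mathfrak n)$ of
the unipotent quantum coordinate ring. It is a domain. In symmetric type we use
a symmetric quiver Hecke algebra over $\CC$. For $u\le u'$ and dominant
$\lambda$, the quantum minor $D(u'\lambda,u\lambda)$ belongs to the dual
canonical basis. It is the class of a determinantial module.

Let $e_i^*$ be the operator on $A_q(\mathfrak n)$ dual to left multiplication
by $e_i$. It satisfies
\begin{equation}\label{eq:leibniz}
e_i^*(YZ)=Y\,e_i^*(Z)+q^{-(\alpha_i,\wt Z)}e_i^*(Y)\,Z.
\end{equation}
For a word $\bfj$ in $I$, let $e_\bfj^*$ be the corresponding composite. Let
$\mathbf W^*(Z)\subset Q^+$ be the set of weights of the words with
$e_\bfj^*Z\ne0$. Define $\mathbf W(Z)$ in the same way using right
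multiplication. The category $\sC_{w,u}$ consists of the modules $M$ such that
$\mathbf W([M])$ lies in the cone spanned by $\Phi^+\cap w\Phi^-$ and
$\mathbf W^*([M])$ lies in the cone spanned by $\Phi^+\cap u\Phi^+$. Put
$\sC_w=\sC_{w,e}$. If $u'$ is a prefix of $u$, then
$\sC_{w,u}\subset\sC_{w,u'}$.

The following two theorems hold in all symmetrizable types.

\begin{theorem}\label{thm:ambient}
Take as variables of $\bs(\overline w)$ the minors
$D(w_k\varpi_{i_k},\varpi_{i_k})$, normalized by the usual powers of $q^{1/2}$.
\begin{enumerate}
\item \textup{(\cite{GY21,KKOP18})} We have
$K(\sC_w)=A_q(\mathfrak n(w))=\overline\cA_q(\bs(\overline w))
=\overline U_q(\bs(\overline w))$. This algebra is generated by $r$ cluster
variables, the normalized dual root vectors. It specializes to $R_w$, and
$D(w_k\lambda,u\lambda)$ specializes to $\Delta(w_k\lambda,u\lambda)$.
\item \textup{(\cite{KKKO18} in symmetric type, \cite{Qin20,McN21} in general)}
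Up to a power of $q^{1/2}$, each cluster monomial belongs to the dual canonical
basis.
\item \textup{(\cite{KKKO18})} In symmetric type, each cluster monomial is, up
to a power of $q^{1/2}$, the class of a real simple module.
\end{enumerate}
\end{theorem}

We also have
\begin{equation}\label{eq:ambient}
R_w=\overline\cA(\bs(\overline w))=\overline U(\bs(\overline w)).
\end{equation}
The first equality follows by specialization. For the second, recall that $R_w$
is a polynomial ring in which the cluster variables are irreducible
\cite{GLS13}. The reduced denominator of an element of
$\overline U(\bs(\overline w))$ is therefore a product of initial mutable
variables. The expansion in the seed mutated at $k$ shows that $x_k$ does not
occur in it.

\begin{theorem}\label{thm:kkop}
Let $u,v\le w$.
\begin{enumerate}
\item \textup{(\cite[Theorem~2.20]{KKOP18})} An element $Z\in K(\sC_w)$ lies in
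the subalgebra $K(\sC_{w,u})$ if and only if $\mathbf W^*(Z)$ contains no
nonzero element of $-uQ^+$. In that case $\mathbf W^*(Z)\subset uQ^+$.
\item \textup{(\cite[Proposition~4.8]{KKOP18})} For dominant $\lambda$, we have
$D(w_k\lambda,\overline v_k\lambda)\in K(\sC_{w,v})$ and
$D(w\lambda,u\lambda)\in K(\sC_{w,u})$.
\item \textup{(\cite{KKOP23})} The determinantial modules with classes
$D(w\varpi_i,v\varpi_i)$, $i\in I$, are central in $\sC_{w,v}$. Inverting them
gives a monoidal category $\tC_{w,v}$, in which simple modules of $\sC_{w,v}$
stay simple. Its Grothendieck ring is the localization of $K(\sC_{w,v})$ at
these classes.
\end{enumerate}
\end{theorem}

\subsection{Commutation and cancellation}
Part (2) of the next lemma is the decategorified form of the centrality proved
in \cite{KKOP23}. We include the argument because the exact exponent matters.

\begin{lemma}\label{lem:commute}
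Let $u\le w$, and let $Z\in K(\sC_w)$ have weight $\beta$.
\begin{enumerate}
\item If $Z\in K(\sC_{w,u})$, then its specialization is $N(u)$-invariant.
\item If $Z\in K(\sC_{w,u})$, then
$D(w\lambda,u\lambda)\,Z=q^{-(w\lambda+u\lambda,\beta)}Z\,D(w\lambda,u\lambda)$
for all dominant $\lambda$.
\item If $YZ\in K(\sC_{w,u})$ for some nonzero homogeneous $Y\in K(\sC_{w,u})$,
then $Z\in K(\sC_{w,u})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At $q=1$, the $e_i^*$ generate the infinitesimal left translations. The
roots of $N(u)$ lie in $-uQ^+$, so the corresponding root vectors kill $Z$ by
Theorem~\ref{thm:kkop}(1).

(2) For $u=e$ this is the commutation rule for the frozen variables of
$\bs(\overline w)$, which can be read off from $\Lambda$. For general $u$, there
is a word $\bfj$ of weight $\lambda-u\lambda$ such that
$e_\bfj^*D(w\lambda,\lambda)$ is a nonzero multiple of $D(w\lambda,u\lambda)$
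\cite[Lemma~9.1.5]{KKKO18}. If $\gamma\in\mathbf W^*(D(w\lambda,\lambda))$, then
$\lambda-\gamma$ is a weight of $V(\lambda)$, so it lies in $u\lambda-uQ^+$.
Hence $\gamma+\gamma'=\lambda-u\lambda$ with
$\gamma'\in\mathbf W^*(Z)\subset uQ^+$ forces $\gamma'=0$.

Now apply $e_\bfj^*$ to the identity for $u=e$ and expand by
\eqref{eq:leibniz}. Only the terms in which every operator acts on the minor
survive. We obtain
\[
q^{-(\lambda-u\lambda,\beta)}D(w\lambda,u\lambda)\,Z
=q^{-(w\lambda+\lambda,\beta)}Z\,D(w\lambda,u\lambda).
\]

(3) Suppose that $Z\notin K(\sC_{w,u})$. Let $h(\gamma)$ be the sum of the
coefficients of $u^{-1}\gamma$ in the simple roots. Choose a word $\bfj$ with
$e_\bfj^*Z\ne0$ whose weight $\gamma$ minimizes $h$. By
Theorem~\ref{thm:kkop}(1), $h(\gamma)<0$, while $h$ is positive on
$\mathbf W^*(Y)\setminus\{0\}$. Minimality and \eqref{eq:leibniz} give
$e_\bfj^*(YZ)=Y\,e_\bfj^*Z\ne0$. As $\gamma\notin uQ^+$, we conclude that
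$YZ\notin K(\sC_{w,u})$.
\end{proof}

\section{Monoidal categorification}\label{sec:main}

\subsection{Degree functions on the mutated seed}
From now on, $X^\bfa$, $x^\bfa$, $\Lambda$, $\bfb_k$ and all exponents refer to
the seed $\ts$ of Definition~\ref{def:seed}. Its variables are homogeneous. We
write $\wt\bfa$ for the weight of $X^\bfa$. The mutated variables are
homogeneous too, so $\wt\bfb_k=0$.

\begin{lemma}\label{lem:lift}
Each minor in Proposition~\ref{pro:monomial} equals $x^\bfa$ for some
$\bfa\in\ZZ_{\ge0}^r$. The corresponding quantum minor equals $X^\bfa$ up to a
power of $q^{1/2}$.
\end{lemma}

\begin{proof}
The minor is a Laurent monomial in $R_w=\overline U(\ts)$, so $\bfa\ge0$. By
Theorem~\ref{thm:ambient}(2), a $q^{1/2}$-power multiple of $X^\bfa$ lies in the
dual canonical basis, and so does the quantum minor. Two elements of this basis
with the same specialization are equal.
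\end{proof}

Let $\Xi_k$ and $H_l$ be the quantum minors corresponding to $\xi_k$ and
$\eta_l$, and put $C_l=D(w\rho,v^l\rho)$. Let $\bfh_l$ and $\bfc_l$ be the
exponents of $H_l$ and $C_l$. By Theorem~\ref{thm:kkop}(2),
\begin{equation}\label{eq:where}
\Xi_k\in K(\sC_{w,v}),\qquad H_l\in K(\sC_{w,v^{l-1}}),\qquad
C_l\in K(\sC_{w,v^l}).
\end{equation}
For $0\le l\le m$, define a linear form on $\ZZ^r$ by
\[
\delta_l(\bfa)=-\tfrac12\bigl(\Lambda(\bfc_l,\bfa)+(w\rho+v^l\rho,\wt\bfa)\bigr).
\]
By \eqref{eq:compatible}, every mutable vertex $k$ of $\ts$ satisfies
\begin{equation}\label{eq:deltab}
\delta_l(\bfb_k)=-d_k\,(\bfc_l)_k\le0.
\end{equation}

\begin{proposition}\label{pro:degrees}
Let $0\le l\le m$.
\begin{enumerate}
\item The form $\delta_l$ vanishes on the exponents of every
$Z\in K(\sC_{w,v^l})$.
\item The form $\delta_l$ is nonnegative on the exponents of every $f\in R_w$.
The sum of the terms of $f$ on which it vanishes is the unique
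$N(v^l)$-invariant function on $\Omega_{v^l}$ that agrees with $f$ on
$\oB_{v^l,w}$.
\item The forms $\delta_0,\dots,\delta_m$ satisfy \textup{(D1)--(D3)}.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $u=v^l$.

(1) We may assume that $Z$ has weight $\beta$. Conjugation by $C_l$ multiplies
$X^\bfa$ by $q^{\Lambda(\bfc_l,\bfa)}$. By Lemma~\ref{lem:commute}(2), it
multiplies $Z$ by $q^{-(w\rho+u\rho,\beta)}$. This proves (1).

We can now compute $\delta_l$ on the basis of $\ZZ^r$ given by
Proposition~\ref{pro:monomial}. By (1) and \eqref{eq:where}, it vanishes on
$\ZZ^J$ and on $\bfh_t$ for $t>l$. For $t\le l$, put $u'=v^{t-1}$ and
$\lambda=\varpi_{j_t}$. Since $C_l\in K(\sC_{w,u'})$,
Lemma~\ref{lem:commute}(2) gives
$\Lambda(\bfc_l,\bfh_t)=(w\lambda+u'\lambda,u\rho-w\rho)$. Also
$\wt\bfh_t=u'\lambda-w\lambda$. Substituting, we find
\begin{equation}\label{eq:deltah}
\delta_l(\bfh_t)=(\rho,\lambda)-(u\rho,u'\lambda)
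=-(u\rho,\,u'\lambda-u\lambda)\qquad(t\le l).
\end{equation}
For $t=l$ this number is $(\alpha_{j_l},\varpi_{j_l})>0$.

(2) Grade $\CC[\Omega_u]=\CC[N(u)]\otimes\CC[\oB_{u,w}]$ as follows. The second
factor has degree zero, and a function of weight $\gamma$ on $N(u)$ has degree
$-(u\rho,\gamma)$. This degree is positive for $\gamma\in\Phi^+\cap u\Phi^-$.
So the grading is nonnegative. By Lemma~\ref{lem:atlas}(1), the degree-zero
component of a function is the unique $N(u)$-invariant function with the same
restriction to $\oB_{u,w}$.

By Lemma~\ref{lem:commute}(1), the $\xi_k$, the $\eta_t$ with $t>l$, and the
minors $\Delta(w\lambda,u\lambda)$ have degree zero. By
Lemma~\ref{lem:atlas}(2), each $\eta_t$ with $t\le l$ is homogeneous, of the
degree computed in \eqref{eq:deltah}. Invert all the $\xi_k$ and $\eta_t$. We
get a graded ring in which each $x^\bfa$ is homogeneous of degree
$\delta_l(\bfa)$. The homogeneous components of $f$ are therefore obtained by
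grouping its terms according to $\delta_l$. This proves (2).

(3) All $\delta_l$ vanish on $\ZZ^J$, and the matrix
$(\delta_l(\bfh_t))_{1\le l,t\le m}$ is triangular with nonzero diagonal. This
gives (D1). Condition (D3) follows from (2), and the inequality in (D2) is
\eqref{eq:deltab}.

Finally, let $k\in E$ be mutable. The $\bfh_t$ span $\ZZ^r/\ZZ^J$, so
$(\bfh_t)_k>0$ for some $t$. The vector $\bfc_{t-1}$ is the sum of the
exponents of the minors $\Delta(w\varpi_j,v^{t-1}\varpi_j)$, $j\in I$. These
exponents are nonnegative, and $\bfh_t$ is one of them. Hence
$(\bfc_{t-1})_k>0$. By \eqref{eq:deltab} we get $\delta_{t-1}(\bfb_k)\ne0$, so
$\bfb_k\notin\ZZ^J$.
\end{proof}

\begin{lemma}\label{lem:frozen}
The support of $\bfc_m$ is the set $J_{\rm fr}$ of frozen vertices of $\bs$.
\end{lemma}

\begin{proof}
By Proposition~\ref{pro:degrees}(1) and (D1), we have $\bfc_m\in\ZZ^J$. If
$k\in J_{\rm uf}$, then $\bfb_k\in\ZZ^J$, and \eqref{eq:deltab} gives
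$(\bfc_m)_k=0$.

Let $k\in J_{\rm fr}$. Then $(\bfc_l)_k>0$ for some $l$. Indeed, if $k$ is
frozen in $\ts$ we may take $l=0$. Otherwise $\bfb_k\notin\ZZ^J$, and we use
(D1) and \eqref{eq:deltab}.

Suppose that $(\bfc_m)_k=0$. Laurent monomials in $R_w$ have nonnegative
exponents, so $x_k$ is not a unit of $\CC[\Omega_v]=R_w[x^{-\bfc_m}]$. Thus it
vanishes at some point of $\Omega_v$. Being a Laurent monomial in the $\xi_p$,
it is $N(v)$-invariant, and so it vanishes on a whole fiber $N(v)\times\{F\}$.
Its multiple $x^{\bfc_l}=\Delta(w\rho,v^l\rho)$ then vanishes on that fiber.
This contradicts Lemma~\ref{lem:atlas}(2).
\end{proof}

\subsection{The cluster algebra structure}

\begin{theorem}\label{thm:quantum}
In every symmetrizable type, and for all $v\le w$,
\[
K(\sC_{w,v})=\overline U_q(\bs),\qquad K(\tC_{w,v})=\cA_q(\bs)=U_q(\bs).
\]
The latter algebra is generated by at most $\ell(w)$ cluster monomials together
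with the frozen variables and their inverses. In symmetric type, every
localized cluster monomial is, up to a power of $q^{1/2}$, the class of a real
simple object. Hence $\tC_{w,v}$ is then a monoidal categorification of
$\cA_q(\bs)$.
\end{theorem}

\begin{proof}
\textit{Step 1: the upper cluster algebra.}
The ring $K(\sC_{w,v})$ is contained in every $K(\sC_{w,v^l})$. By
Proposition~\ref{pro:degrees}(1) and (D1), it lies in $\cT_J$.

Conversely, let $Z\in K(\sC_w)\cap\cT_J$ be homogeneous. By
Proposition~\ref{pro:monomial} and Lemma~\ref{lem:lift}, the torus $\cT_J$ is
generated by the $\Xi_k^{\pm1}$. So there is a monomial $Y$ in the $\Xi_k$ such
that $YZ$ is a polynomial in them. By \eqref{eq:where} and
Lemma~\ref{lem:commute}(3), $Z\in K(\sC_{w,v})$. Using
Theorem~\ref{thm:ambient}(1) and Lemma~\ref{lem:intersection}, we obtain
\[
K(\sC_{w,v})=K(\sC_w)\cap\cT_J=\overline U_q(\ts)\cap\cT_J=\overline U_q(\bs).
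\]

\medskip\noindent\textit{Step 2: localization.}
Up to a power of $q$, the product of the $D(w\varpi_i,v\varpi_i)$ is $C_m$. By
Lemma~\ref{lem:frozen}, inverting $C_m$ is the same as inverting all frozen
variables of $\bs$. Thus $K(\tC_{w,v})=U_q(\bs)$ by Theorem~\ref{thm:kkop}(3).
Propositions~\ref{pro:retraction} and~\ref{pro:degrees}(3) give
$U_q(\bs)=\cA_q(\bs)$. They also show that the images under $\pi$ of the $r$
generators of $K(\sC_w)$ generate an algebra between $\overline U_q(\bs)$ and
$\cA_q(\bs)$. Each image is zero or a localized cluster monomial, which proves
the assertion about generators.

\medskip\noindent\textit{Step 3: symmetric type.}
A cluster monomial of $\bs$ is a cluster monomial of $\ts$. By
Theorem~\ref{thm:ambient}(3), it is the normalized class of a real simple
module. This class lies in $K(\sC_{w,v})$ by Step~1, so the module lies in
$\sC_{w,v}$, as was first shown in \cite{Bi26}. Up to normalization, a
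localized cluster monomial is a cluster monomial times a power of $C_m^{-1}$.
Since $C_m$ is the class of an invertible central object, the last assertion
follows from Theorem~\ref{thm:kkop}(3).
\end{proof}

\begin{theorem}\label{thm:classical}
In every symmetrizable type, and for all $v\le w$, we have
$R_w^{N(v)}=\overline U(\bs)$. Restriction of functions gives
\[
\cA(\bs)=U(\bs)\cong\CC[\oB_{v,w}].
\]
Each cluster monomial of $R_w$ restricts on $\oB_{v,w}$ to zero or to a
localized cluster monomial.
\end{theorem}

\begin{proof}
An $N(v)$-invariant function is invariant under every $N(v^l)$. By
Proposition~\ref{pro:degrees}(2) and (D1), its exponents lie in $\ZZ^J$.
Conversely, each $x^\bfa$ with $\bfa\in\ZZ^J$ is a Laurent monomial in the
invariants $\xi_k$. So \eqref{eq:ambient} and Lemma~\ref{lem:intersection} give
$R_w^{N(v)}=\overline U(\bs)$. By Lemmas~\ref{lem:frozen}
and~\ref{lem:atlas}(1),
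\[
U(\bs)=R_w^{N(v)}[x^{-\bfc_m}]=\CC[\Omega_v]^{N(v)}\cong\CC[\oB_{v,w}].
\]
Proposition~\ref{pro:retraction} at $q=1$ gives $\cA(\bs)=U(\bs)$.

For $f\in R_w$, let $f_0$ be the sum of its terms on which $\delta_m$ vanishes.
By Proposition~\ref{pro:degrees}(2), $f_0$ lies in $\CC[\Omega_v]^{N(v)}=U(\bs)$
and agrees with $f$ on $\oB_{v,w}$. In particular, its exponents lie in
$\ZZ^J$, so $f_0=\pi(f)$. The last assertion now follows from
Proposition~\ref{pro:retraction}.
\end{proof}

\subsection{Counterexamples in finite type}
For a subset $L$ of a finite Dynkin diagram, let $w_L$ be the longest element
of the corresponding parabolic subgroup. Put $v=w_L$ and $w=w_Lw_0$. We
consider two cases, each with a distinguished weight $\beta$.
\begin{enumerate}
\item[(a)] Type $D_4$, with central vertex $0$ and $L=\{1,2,3\}$. Then
$v=s_1s_2s_3$ and $w=s_0vs_0vs_0$, of length $9$, so $v\le w$. Put
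$\beta=2\alpha_0+\alpha_1+\alpha_2+\alpha_3$.
\item[(b)] Type $A_7$, with $L=I\setminus\{3,5\}$. In one-line notation,
$v=32154876$ and $w=67845123$, and $v\le w$ by the tableau criterion. Put
$\beta=\varpi_3+\varpi_5$, whose coordinates in the simple roots are
$(1,2,3,3,3,2,1)$.
\end{enumerate}

\begin{theorem}\label{thm:counter}
In cases \textup{(a)} and \textup{(b)}, the algebra $K(\sC_{w,v})$ is not
generated by the cluster variables of $K(\sC_w)$ that it contains. For every
reduced expression of $w$, we have
$\overline\cA_q(\bs)\ne\overline U_q(\bs)$ and
$\overline\cA(\bs)\ne\overline U(\bs)$.
\end{theorem}

Enlarging the Dynkin diagram changes neither the category nor the seed, so this
implies Theorem~\ref{thm:B}.

\begin{proof}
The algebra $K(\sC_{w,v})$ specializes onto $S:=R_w^{N(v)}$ by
\cite[Theorem~2.20 and Remark~2.19]{KKOP18}. Let $S'\subset S$ be generated by
the cluster variables of $R_w$ that lie in $S$. By Theorems~\ref{thm:quantum}
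and~\ref{thm:classical}, it suffices to prove that $S'_\beta\ne S_\beta$.

Write $U^+=U_L\ltimes U^L$, where $U_L$ lies in the Levi subgroup of type $L$
and $U^L$ is the unipotent radical of the parabolic subgroup. Both $N(v)$ and
$U^+\cap\dot wU^+\dot w^{-1}$ equal $U_L$. So $S$ consists of the functions on
$U^+$ that are invariant under left and right translation by $U_L$.
Equivalently, $S=\CC[U^L]^{U_L}$ for the conjugation action.

\medskip\noindent\textit{Step 1: $\beta$ is not a sum of two nonzero weights of
$S$.}
A nonzero element of $S_\gamma$ is a highest weight vector of weight $-\gamma$
for the Levi subgroup. Hence $(\gamma,\alpha_j)\le0$ for $j\in L$. As $\beta$
is orthogonal to these $\alpha_j$, so is each summand $\gamma\in Q^+$ in a
decomposition of $\beta$. In case (a), this makes $\gamma$ an integer multiple
of $\beta$. In case (b), it gives
\[
\gamma=\bigl(a,\,2a,\,3a,\,\tfrac32(a+b),\,3b,\,2b,\,b\bigr),
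\qquad a,b\in\{0,1\},
\]
and integrality forces $a=b$. In both cases $\gamma\in\{0,\beta\}$. Therefore
$S'_\beta$ is spanned by cluster variables.

\medskip\noindent\textit{Step 2: $\dim S_\beta\ge1$ in case \textup{(a)}, and
$\dim S_\beta\ge3$ in case \textup{(b)}.}
In case (a), $\beta$ is the only root in which $\alpha_0$ has coefficient $2$.
The grading of the Lie algebra of $U^L$ by this coefficient is stable under the
Levi subgroup. So the $\beta$-coordinate of the logarithm is a nonzero element
of $S_\beta$.

In case (b), $U^L$ consists of the block matrices
\[
\begin{pmatrix}1_3&A&C\\0&1_2&B\\0&0&1_3\end{pmatrix}.
\]
The coefficients of $1,t,t^2$ in $\det(C+tAB)$ lie in $S_\beta$. They are
nonzero, as one sees by taking $C=1_3$ and $AB=\operatorname{diag}(1,1,0)$.
They have different degrees in $A$, so they are linearly independent.

\medskip\noindent\textit{Step 3: $S_\beta$ contains no cluster variable in case
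\textup{(a)}, and at most two in case \textup{(b)}.}
By \cite{GLS11}, a cluster variable of $R_w$ of weight $\beta$ is the character
$\varphi_M$ of a rigid module $M$ of dimension vector $\beta$ over the
preprojective algebra. The value of $\varphi_M$ on a monomial in the Chevalley
generators is the Euler characteristic of the variety of composition series of
$M$ of that type.

Suppose that the simple module at a vertex $j$ occurs in the socle of $M$.
Remove whole isotypic components of the socle one after another, starting with
$j$. The composition series of the resulting type form a product of flag
varieties, so $\varphi_M$ is nonzero on the corresponding monomial. The same
argument applies to the top. But an element of $S$ vanishes on all monomials
that begin or end with a letter in $L$. Hence, if $\varphi_M\in S$, the top and
the socle of $M$ are supported on $I\setminus L$.

Crawley-Boevey's formula \cite[Lemma~1]{CB00} states that
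$\dim\Ext^1(M,M)=2\dim\End M-(\beta,\beta)$. So $\dim\End M$ is $1$ in case (a)
and $3$ in case (b). Note that a simple module occurring in both the top and
the socle gives an endomorphism of rank one. In case (a), the simple module at
$0$ occurs in both. This contradicts $\End M=\CC$.

In case (b), write the arrows as $a_j\colon M_j\to M_{j+1}$ and
$b_j\colon M_{j+1}\to M_j$. The relations are $b_ja_j=a_{j-1}b_{j-1}$, with
absent arrows equal to zero. These maps define a nilpotent endomorphism
$\theta$ of $M$. As the socle vanishes at $1$, the map $a_1$ is injective. If
$a_2y=0$, then $a_1b_1y=b_2a_2y=0$, so $b_1y=0$. Then $y$ lies in the socle,
and $y=0$. Thus $a_2$ is injective. Dually, $b_1$ and $b_2$ are surjective. It
follows that
\[
\theta^2|_{M_3}=a_2a_1b_1b_2\ne0.
\]
So $M_3\cong\CC[\theta]/(\theta^3)$ as a $\CC[\theta]$-module, and by symmetry
the same holds for $M_5$.

Therefore $1,\theta,\theta^2$ is a basis of $\End M$. Every nonzero
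endomorphism is then nonzero on both $M_3$ and $M_5$, so none has rank one.
Consequently the top and the socle have disjoint supports in $\{3,5\}$, and the
top is supported at a single vertex $p$. The module $M$ is generated by $M_p$,
and hence by one vector of $M_p$. It is thus a quotient of the indecomposable
projective module at $p$, which has dimension vector
$\varpi_p-w_0\varpi_p=\beta$. So $M$ is one of these two projective modules.

\medskip
By Steps~1 and~3, $S'_\beta=0$ in case (a) and $\dim S'_\beta\le2$ in case (b).
Step~2 gives $S'_\beta\ne S_\beta$.
\end{proof}

\begin{example}[The effect of localization in type $D_4$]
In case (a), take the reduced expression $\overline w=(0,1,2,3,0,1,2,3,0)$. One
mutates at the positions $2,3,4$ and deletes $6,7,8$. The seed $\bs$ has
mutable vertices $1,5$ and frozen vertices $2,3,4,9$. With $f=x_2x_3x_4$, its
exchange relations are
\[
x_1x_1'=x_5^2+f,\qquad x_5x_5'=x_1^2x_9+f.
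\]
By Lemma~\ref{lem:member}, the element
\[
\zeta=\frac{x_1^2x_9+x_5^2+f}{x_1x_5}
\]
lies in $\overline U(\bs)$. Its weight is $\beta$, which is also the weight of
Leclerc's imaginary vector in type $D_4$ \cite{Lec03}. By the proof above,
$\zeta\notin\overline\cA(\bs)$. On the other hand,
\[
f\zeta=x_1'x_5'-x_1x_5x_9,
\]
so $\zeta\in\cA(\bs)$, in agreement with Theorem~\ref{thm:classical}.
\end{example}

\end{document}
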